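# Measure rigidity without entropy on adelic homogeneous spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected linear algebraic group over $\mathbb Q$, and $T$ a split torus whose centraliser is a torus. We prove that every ergodic probability on $G(\mathbb Q)\backslash G(\mathbb A)$ for the action of $T(\mathbb Q)$, or of $T(\mathbb A)$, is homogeneous. No entropy is assumed, $T$ may have rank one, and it suffices that $T$ act at polynomially many primes. For such tori this is the adelic form of the measure rigidity conjecture of Katok–Spatzier and Margulis, previously known for $\mathrm{SL}_2$. We deduce the unique ergodicity of the adelic diagonal group of $\mathrm{SL}_n$, and the Cassels–Swinnerton-Dyer conjecture over polynomially many places.

## 1. Introduction

### 1.1. Motivations

By Ratner's theorem, the ergodic measures of a unipotent flow are *homogeneous*: each is carried by one orbit of its stabiliser. Following Furstenberg [F], Katok and Spatzier [KS] and Margulis [M] predicted the same for diagonalisable groups of higher rank, apart from rank one factors. The topological counterpart of this prediction contains the conjecture of Cassels and Swinnerton-Dyer on products of linear forms [CSD].

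At finitely many places, the classification theorems known to us assume positive entropy. On an adelic quotient a torus acts at infinitely many places, and one may hope to classify all of its invariant probabilities. We do so for every torus whose centraliser is a torus.

### 1.2. Previous work

Positive entropy measures are understood for maximal split tori [EKL, EL15], and for general higher rank groups on irreducible quotients of forms of $\mathrm{SL}_2^k$ [EL23].

Without entropy, Lindenstrauss proved that the adelic diagonal group is uniquely ergodic on $\mathrm{SL}_2(\mathbb Q)\backslash\mathrm{SL}_2(\mathbb A)$ [L, Theorem 1.4]. Einsiedler and Lindenstrauss [EL23, §1.3] extended the classification to diagonal subgroups of polynomial growth in $\mathrm{SL}_2$ over a number field. Their growth condition is weaker than ours, so our theorem does not contain theirs. The analogue on the circle is due to Einsiedler and Fish [EF].

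We know of no such classification when $G$ has an absolutely simple factor of rank at least two. For the one-parameter groups in Theorem 1 below, we know of none in that case even under a positive entropy assumption.

### 1.3. Two particular cases

A set $\mathcal P$ of primes has *polynomial growth* if, for some $\kappa>0$ and all large $Q$,
$$\#\{q\in\mathcal P: q\le Q\}\ge Q^\kappa .$$
A set $S$ of places is *large* if it contains such a set. We write $\mathbb A_S$ for the restricted product of the $\mathbb Q_v$ over $v\in S$.

**Theorem 1.** *Let $n\ge2$, let $T\subset \mathrm{SL}_n$ be the diagonal torus, and let $X=\mathrm{SL}_n(\mathbb Q)\backslash \mathrm{SL}_n(\mathbb A)$.*

1. *If $S$ is large, every ergodic $T(\mathbb A_S)$-invariant probability $\mu$ on $X$ is homogeneous. There is a subfield $E\subset M_n(\mathbb Q)$, in which all places of $S$ split completely, whose centraliser $H\subset\mathrm{SL}_n$ has the following property. For some $g$ with $gT(\mathbb A_S)g^{-1}\subset H(\mathbb A)$, the measure $\mu$ is carried by the image of $H(\mathbb A)g$ and is invariant under $g^{-1}H^{\rm der}(\mathbb A)g$.*
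2. *If $S$ contains a set of primes of natural density greater than $1/2$, the Haar probability is the only $T(\mathbb A_S)$-invariant probability on $X$.*
3. *Every ergodic invariant probability for $T(\mathbb Q)$ is homogeneous. The same holds for the group of all $\mathrm{diag}(t^{m_1},\dots,t^{m_n})$, with $t\in\mathbb Q^\times$ or with $t\in\mathbb A^\times$, if the $m_i$ are distinct integers with sum $0$ and greatest common divisor $1$.*

**Theorem 2.** *Let $n\ge2$ and let $S$ be large, with $\infty\in S$. For $v\in S$ let $g_v\in \mathrm{GL}_n(\mathbb Q_v)$, with $g_v\in\mathrm{GL}_n(\mathbb Z_v)$ for almost all $v$. Let $F_v(\xi)$ be the product of the coordinates of the row vector $\xi g_v$. If*
$$\inf_{\xi\in\mathbb Z^n\smallsetminus\{0\}}\ \prod_{v\in S}|F_v(\xi)|_v>0,$$
*then all the $F_v$ are constant multiples of one norm form of a number field of degree $n$.*

### 1.4. Sources of the method

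Bourgain and Lindenstrauss [BL] showed that overlaps between Hecke translates of a thin tube produce rational elements of small height. Einsiedler and Lindenstrauss [EL23, §1.5] observed that an argument of this kind, run conditionally on leafwise measures, yields unipotent invariance. Our Proposition 9 is a covering version of their observation, valid in any group.

Lemma 8 follows Einsiedler and Katok [EK]. The technique of dividing by all the unipotent invariance, and recovering the measure from its image, is used by Richard and Zamojski [RYZ, Part 2]. The isolation argument for Theorem 2 is that of [CSD] and [LW].

The new difficulty beyond $\mathrm{SL}_2$ is that the rational elements may be singular, and may lie in different subgroups at different scales. We obtain a regular element from any prime that does not divide a certain discriminant. Regularity then forces consecutive scales to give the same torus.

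### 1.5. Plan of the article

Sections 2 and 3 give the setting and the main theorem. Section 4 deduces Theorems 1 and 2 from it. Sections 5 to 7 contain its proof, and two Diophantine lemmas are postponed to the Appendix.

## 2. Setting

### 2.1. The adelic quotient

Let $G$ be a connected linear algebraic group over $\mathbb Q$, with Lie algebra $\mathfrak g$. Put $X=G(\mathbb Q)\backslash G(\mathbb A)$, and write $[g]$ for the coset of $g$. The group $G(\mathbb A)$ and its subgroups $G(\mathbb Q_v)$ act on the right. A probability $\mu$ on $X$ lifts to a left $G(\mathbb Q)$-invariant Radon measure $\tilde\mu$ on $G(\mathbb A)$.

Let $H$ be a connected $\mathbb Q$-subgroup. Then $H(\mathbb Q)\backslash H(\mathbb A)$ injects into $X$. The adelic points of the simply connected cover of the derived group of $H/R_u(H)$ map to $(H/R_u(H))(\mathbb A)$. We denote by $H(\mathbb A)^+$ the inverse image in $H(\mathbb A)$ of their image. It contains all commutators of $H(\mathbb A)$ [D, §2.0].

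### 2.2. The acting group

A torus or a cocharacter of $G$ is *regular* if its centraliser is a torus. We consider subgroups $A\subset G(\mathbb A)$ which satisfy two hypotheses.

**(Sp)** For every place $v$ there is a split $\mathbb Q_v$-torus $D_v\subset G_{\mathbb Q_v}$, possibly trivial, such that the closure of the projection of $A$ to $G(\mathbb Q_v)$ is a subgroup of finite index of $D_v(\mathbb Q_v)$.

**(Reg)** There are a set $\mathcal P$ of primes of polynomial growth, a constant $C\ge1$ and a compact subgroup $K\subset G(\mathbb A_f)$ such that, for each $q\in\mathcal P$:

- $D_q$ has a regular cocharacter $\lambda_q$ whose weights on $\mathfrak g$ lie in $[-C,C]$, and $\lambda_q(\mathbb Z_q^\times)\subset K$;
- $A$ contains an element $b_q\in G(\mathbb R)\,\lambda_q(q)\,K$ whose real component satisfies $\|\mathrm{Ad}\,b_{q,\infty}^{\pm1}\|\le q^C$.

By (Sp), the group $A$ is abelian. Both hypotheses are preserved under conjugation by $G(\mathbb A)$, and on replacing $G$ by a connected $\mathbb Q$-subgroup whose adelic points contain $A$. Hypothesis (Reg) also passes to quotients of $G$, since the centraliser of a torus maps onto the centraliser of its image [B, 11.14].

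### 2.3. Examples

Let $T\subset G$ be a regular $\mathbb Q$-torus. Fix a geometric cocharacter $\lambda$ of $T$ on which no non-zero weight of $\mathfrak g$ vanishes, and let $K$ be the maximal compact subgroup of $T(\mathbb A_f)$.

(a) Let $S$ contain a set of polynomial growth of primes which split $T$. Let $A$ be the restricted product, over $v\in S$, of the $\mathbb Q_v$-points of the maximal split subtorus of $T_{\mathbb Q_v}$. We take for $\lambda_q$ a Galois conjugate of $\lambda$, and $b_q=\lambda_q(q)\in T(\mathbb Q_q)$.

(b) Let $T$ be split, and $T(\mathbb Q)\subset A\subset T(\mathbb A)$. We take $b_q=\lambda(q)\in T(\mathbb Q)$.

## 3. Statements

### 3.1. The main theorem

**Theorem 3.** *Assume* (Sp) *and* (Reg)*, and let $\mu$ be an ergodic $A$-invariant probability on $X$. There are a connected $\mathbb Q$-subgroup $H$ and an element $g\in G(\mathbb A)$, with $gAg^{-1}\subset H(\mathbb A)$, such that the group*
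$$\Sigma=\overline{H(\mathbb Q)\,H(\mathbb A)^+\,gAg^{-1}}$$
*has the following property: $\mu$ is carried by $[\Sigma g]$ and is invariant under $g^{-1}\Sigma g$. In particular $\mu$ is homogeneous.*

### 3.2. Comments

The group $G$ need not be reductive, and $X$ need not have finite volume. The theorem makes no assertion about actions at finitely many places.

Regularity cannot be omitted. Let $T\subset\mathrm{SL}_2$ be diagonal, and take $G=\mathrm{SL}_2\times\mathrm{SL}_2$ and $A=T(\mathbb A_f)\times T(\mathbb R)$. All the other conditions hold. Take the product of the Haar probability on the first factor with a non-homogeneous ergodic measure of the geodesic flow on the second. It is $A$-ergodic and not homogeneous.

### 3.3. Complement: non-split tori

**Corollary 4.** *Let $T\subset G$ be any regular $\mathbb Q$-torus, and let $A$ be as in §2.3(a), with $S$ the set of all places. Every ergodic $T(\mathbb A)$-invariant probability on $X$ is the average, over the compact group $T(\mathbb A)/A$, of the translates of one homogeneous probability.*

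*Proof.* The primes which split $T$ have polynomial growth, by Chebotarev's theorem. The quotient $T(\mathbb A)/A$ is compact: so is each $T(\mathbb Q_v)/D_v(\mathbb Q_v)$, and $T(\mathbb Q_v)=D_v(\mathbb Q_v)T(\mathbb Z_v)$ for almost all $v$. This compact group acts ergodically on the space of $A$-ergodic components, which therefore form a single orbit. Theorem 3 applies to them. ∎

## 4. From Theorem 3 to the case of $\mathrm{SL}_n$

### 4.1. Proof of Theorem 1

Statement (3) is the case §2.3(b). For (1), take $H$ and $g$ from Theorem 3. For $v\in S$ the group $H$ contains the maximal torus $g_vTg_v^{-1}$.

Suppose that $H$ stabilises a proper non-zero subspace of $\mathbb Q^n$. The determinant on that subspace is a character $\chi$ which is non-trivial on $g_vTg_v^{-1}$. Then $|\chi|_{\mathbb A}$ sends $\mu g^{-1}$ to a probability on $\mathbb R_{>0}$ invariant under a non-trivial dilation, which is impossible.

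So $H$ is irreducible over $\mathbb Q$, hence reductive. Having maximal rank, it is conjugate over $\overline{\mathbb Q}$ to a block diagonal group. Its commutant $E$ in $M_n(\mathbb Q)$ is thus commutative, and is a field by Schur's lemma. Moreover $H$ is the centraliser of $E$, and $H(\mathbb A)^+=H^{\rm der}(\mathbb A)$. For $v\in S$ the algebra $g_v^{-1}Eg_v$ is diagonal, so $v$ splits completely in $E$. This proves (1).

In case (2), Chebotarev's theorem gives $E=\mathbb Q$, so every ergodic component is the Haar probability. ∎

### 4.2. Proof of Theorem 2

We rescale so that $\det g_v=1$, and set $g_v=1$ for $v\notin S$. Put $A=T(\mathbb A_S)$ and $\mathcal Z=\overline{[g]A}$.

Suppose that $0\ne\xi\in\mathbb Q^n$ and $t\in A$ satisfy $\xi gt\in(-\varepsilon,\varepsilon)^n\times\widehat{\mathbb Z}^n$. Then $\xi$ is integral outside $S$, and $\prod_{v\in S}|F_v(\xi)|_v\le\varepsilon^n$. Clearing the denominator of $\xi$ does not change this product. The hypothesis therefore bounds $\varepsilon$ from below, and $\mathcal Z$ is compact by Mahler's criterion.

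It suffices to find a field $E\subset M_n(\mathbb Q)$ of degree $n$ with $g_v^{-1}Eg_v$ diagonal for all $v\in S$. Indeed we then have $F_v(\xi e)=N_{E/\mathbb Q}(e)F_v(\xi)$ for $e\in E$.

We shall use the following fact.

(∗) *If $[h]\in\mathcal Z$, $v\in S$ and $0\neq\xi\in\mathbb Q^n$, then no coordinate of $\xi h_v$ vanishes.*

Otherwise $T(\mathbb Q_v)$ would contract $\xi h_v$ to $0$, contradicting compactness. In particular $\mathcal Z$ contains no orbit of a root group $u_{kl}(c)=1+cE_{kl}$, $c\in\mathbb Q_v$.

**A torus orbit.** As $A$ is abelian, $\mathcal Z$ carries an ergodic invariant probability. The field $E$ attached to it by Theorem 1 has degree $n$, since otherwise the measure would be invariant under a root group. So $H$ is an anisotropic torus, and there is $[h]\in\mathcal Z$ with $h_v^{-1}Hh_v=T$ for all $v\in S$. The set $\mathcal T=[H(\mathbb A)h]$ is compact and $A$-invariant.

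Write $\gamma_igt_i=h\epsilon_i$, with $\gamma_i\in\mathrm{SL}_n(\mathbb Q)$, $t_i\in A$ and $\epsilon_i\to1$. Suppose that, for each $v\in S$, the matrix $\epsilon_{i,v}$ is diagonal for all large $i$. Then $g_v^{-1}\gamma_i^{-1}E\gamma_ig_v$ spans the diagonal algebra for large $i$. Looking at one place, we see that $\gamma_i^{-1}E\gamma_i$ is eventually constant, and this field is the one we seek.

**Isolation.** Assume instead that, at some $v\in S$ and along a subsequence, a fixed off-diagonal entry of $\epsilon_{i,v}$ is non-zero. Choose an element of $T(\mathbb Q_v)$ whose eigenvalues have distinct absolute values and which expands this entry. Conjugate $\epsilon_{i,v}$ by its powers until some off-diagonal entry first reaches absolute value $1$. In the limit we obtain $zu\in\mathcal Z$, with $z\in\mathcal T$ and $u\ne1$ unipotent, triangular for some ordering of the basis.

The roots of the non-zero off-diagonal entries of $u$ span a pointed cone. Choose one on an extreme ray, and a cocharacter which fixes this entry and contracts the others. Taking a further limit, and changing $h$ within $H(\mathbb A)h$, we obtain $[h]u_{kl}(c)\in\mathcal Z$ with $c\in\mathbb Q_v^\times$.

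Write $h_v^{-1}eh_v=\mathrm{diag}(\sigma_je)$ for $e\in E$. Let $\eta\in E$ have norm one and be a unit outside $S$. The part of $h^{-1}\eta h$ at $S$ lies in $A$, and its part outside $S$ lies in a fixed compact group. Translating by the former and taking limits, we find in $\mathcal Z$ a point represented at $v$ by $h_vu_{kl}(c')$, for every $c'\in c\,\Xi$. Here $\Xi$ is the closure in $\mathbb Q_v^\times$ of the group of ratios $\sigma_l\eta/\sigma_k\eta$.

The group $\Xi$ is open. To see this, let $q\in S$ be a prime, and $\mathfrak Q$ a prime above $q$ of the field generated by the $\sigma_jE$. Since $q$ splits completely, the primes $\sigma_j^{-1}\mathfrak Q$ of $E$ are distinct. Let $\pi$ generate a power of $\sigma_l^{-1}\mathfrak Q$, and take $\eta=\pi^n/N_{E/\mathbb Q}(\pi)$. The corresponding ratio is a unit away from $q$, but not at $\mathfrak Q$. Two values of $q$ give two multiplicatively independent ratios, and a closed subgroup of $\mathbb Q_v^\times$ containing two such elements is open.

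By density there is $\xi\in\mathbb Q^n$ such that $y=\xi h_v$ satisfies $c'=-y_l/y_k\in c\,\Xi$. The $l$-th coordinate of $\xi h_vu_{kl}(c')$ then vanishes, contradicting (∗). ∎

## 5. Proof of Theorem 3 – Reduction and Ratner theory

*We argue by induction on $\dim G$. In this section we reduce to the case where the unipotent invariance of $\mu$ comes from a normal subgroup $L$. Sections 6 and 7 will show that $G/L$ is a torus.*

### 5.1. Equivariant families of subgroups

**Lemma 5.** *Let a split torus $D$ over $\mathbb Q_v$ act linearly on a projective space. A probability on the $\mathbb Q_v$-points which is invariant under a subgroup of finite index of $D(\mathbb Q_v)$ is carried by the fixed points of $D$.*

*Proof.* For each cocharacter $\chi$ of $D$, the subgroup contains some $\chi(t)$, with $t>1$ if $v=\infty$, and $t$ a positive power of $v$ otherwise. Every forward orbit of $\chi(t)$ converges to a point fixed by $\chi$. By Poincaré recurrence almost every point is equal to its limit. We apply this to a basis of the cocharacters. ∎

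The lemma applies to Grassmannians and, by Chevalley's theorem, to the varieties $H\backslash G$.

An *equivariant family* is a Borel map $g\mapsto L_g$ to the countable set of $\mathbb Q$-subgroups of $G$ such that
$$L_{\gamma gb}=\gamma L_g\gamma^{-1}\qquad(\gamma\in G(\mathbb Q),\ b\in A).$$
It need only be defined on an invariant $\tilde\mu$-conull subset of $G(\mathbb A)$.

**Lemma 6.** *Suppose that some equivariant family is not almost everywhere equal to one normal subgroup. Then $\mu$ is carried by $[H(\mathbb A)g]$, for a proper connected $\mathbb Q$-subgroup $H$ and some $g$ with $gAg^{-1}\subset H(\mathbb A)$.*

*Proof.* By ergodicity almost every $L_g$ is $G(\mathbb Q)$-conjugate to a fixed group $L$, which is not normal. Let $N$ be its normaliser and $H=N^0$. Choosing representatives with $L_g=L$ lifts $\mu$ equivariantly to $N(\mathbb Q)\backslash G(\mathbb A)$. Averaging over finite fibres then lifts it to an $A$-invariant probability $\mu'$ on $H(\mathbb Q)\backslash G(\mathbb A)$.

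We apply Lemma 5 to the image of $\mu'$ in each $(H\backslash G)(\mathbb Q_v)$. It gives $gAg^{-1}\subset H(\mathbb A)$ for $\mu'$-almost every $g$. The finite set of cosets $H(\mathbb A)g$ that occur above a point of $X$ is therefore $A$-invariant, hence almost everywhere constant. Any one of these cosets has the required property. ∎

In the situation of Lemma 6 we conclude by applying the induction hypothesis to $H$, $gAg^{-1}$ and $\mu g^{-1}$. So we assume from now on:

**(Min)** Every equivariant family is almost everywhere equal to one normal subgroup.

### 5.2. Unipotent invariance

We use Ratner's theorem [R, MT] in the following form [T, Theorem 2].

> Let $S\ni\infty$ be finite, $\Gamma=\mathrm{SL}_m(\mathbb Z[1/S])$, and let $W\subset\mathrm{SL}_m(\mathbb Q_S)$ be generated by one-parameter unipotent subgroups. Every ergodic $W$-invariant probability on $\Gamma\backslash\mathrm{SL}_m(\mathbb Q_S)$ is carried by a set $\Gamma P'h$ and is invariant under $h^{-1}P'h\supset W$, where $P'$ has finite index in $P(\mathbb Q_S)$ for some $\mathbb Q$-subgroup $P$.

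We fix a prime $p\in\mathcal P$, and put $\Pi=\{\infty,p\}$. For a $\mathbb Q$-subgroup $L$, let $L^+\subset L(\mathbb Q_\Pi)$ be the group generated by the unipotent elements.

**Lemma 7.** *There is a connected normal $\mathbb Q$-subgroup $L$ such that:*

1. *no proper $\mathbb Q$-subgroup of $L$ contains $L^+$;*
2. *$L^+$ preserves $\mu$;*
3. *$L$ contains every one-parameter unipotent subgroup of $G(\mathbb R)$ or $G(\mathbb Q_p)$ which preserves $\mu$.*

*Proof.* Let $W\subset G(\mathbb Q_\Pi)$ be generated by the one-parameter subgroups in (3). It is normalised by $A$. Let $L_g$ be the smallest $\mathbb Q$-subgroup with $gWg^{-1}\subset L_g(\mathbb Q_\Pi)$. This is an equivariant family. By (Min) it is almost everywhere equal to a normal subgroup $L$, which is connected and satisfies (1) and (3).

Embed $G$ in $\mathrm{SL}_m$. By strong approximation, $\mathrm{SL}_m(\mathbb Q)\backslash\mathrm{SL}_m(\mathbb A)$ is the inverse limit of the spaces $\Gamma\backslash\mathrm{SL}_m(\mathbb Q_S)$, for finite $S\supset\Pi$. Let $\mu_S$ be the image of $\mu$ in such a space.

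Almost every $W$-ergodic component of $\mu_S$ lives on a set $\Gamma P'h$ which contains the image of a point $[g]$ with $L_g=L$. We may thus take $h=(\delta g)_S$, with $\delta\in\mathrm{SL}_m(\mathbb Q)$. From $hWh^{-1}\subset P'$ we get $\delta L\delta^{-1}\subset P$. One-parameter subgroups are divisible, so $P'$ contains $\delta L^+\delta^{-1}$. Hence the component is invariant under $g^{-1}L^+g=L^+$. So is $\mu_S$, for every $S$, and (2) follows. ∎

### 5.3. Passing to a quotient

Write $\bar G=G/L$, and denote images in $\bar G$ by a bar. Put
$$\Lambda=\overline{G(\mathbb Q)L^+},\qquad Y=\Lambda\backslash G(\mathbb A),$$
and let $\bar\mu$ be the image of $\mu$ in $Y$. The group $L^+$ acts trivially on $Y$. The image of $\Lambda$ in $\bar G(\mathbb A)$ lies in the discrete group $\bar G(\mathbb Q)$.

The subgroup $L^+$ of $G(\mathbb A)$ is closed, normal and unimodular. So the right invariance of $\tilde\mu$ under $L^+$ implies its left invariance. It follows that $\tilde\mu$ is left $\Lambda$-invariant, and so is every right translate of $\tilde\mu$.

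For a probability on $X$ whose lift has this invariance, the conditional measures on the fibres of $X\to Y$ are the translates of the Haar probability of $G(\mathbb Q)\backslash\Lambda$. Such a probability is thus determined by its image in $Y$. In particular,
$$\text{an element of } G(\mathbb A) \text{ which preserves } \bar\mu \text{ also preserves } \mu. \tag{5.1}$$

## 6. Proof of Theorem 3 – Leafwise measures and covering

*We show that the leafwise measures of $\bar\mu$ have no symmetry. They then nearly determine the position of a point in the directions moved by $b_p$. Since the $b_q$ nearly preserve them, many translates of a point must fall into the same thin tube.*

### 6.1. Horospherical subgroups

Put $a=b_p$, and let $B$ be the countable group generated by the $b_q$. For each sign, with $j\to+\infty$, define
$$U^\pm=\{u\in G(\mathbb Q_\Pi):a^{\pm j}ua^{\mp j}\to1\},\qquad P^\pm=\{h\in G(\mathbb A):a^{\pm j}ha^{\mp j}\text{ is bounded}\}.$$
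The element $a$ is diagonalisable at $\infty$ and at $p$, and lies in a compact subgroup away from these places. Hence the product map $U^+\times P^-\to G(\mathbb A)$ is a local homeomorphism at the identity. Also, the elements of $P^-$ near $1$ stay near $1$ under $h\mapsto a^{-j}ha^j$, uniformly in $j\ge0$. The same holds with the signs exchanged.

Let $V^\pm=V^\pm_\infty\times V^\pm_p$ be the image of $U^\pm$ in $\bar G(\mathbb Q_\Pi)$. The kernel of $U^\pm\to V^\pm$ lies in $L^+$, so $V^\pm$ acts on $Y$. This action is free, because an element of $\bar G(\mathbb Q)$ which is trivial at one place is trivial. By (5.1) and Lemma 7(3),
$$\text{no non-trivial one-parameter subgroup of } V^\pm_\infty \text{ or } V^\pm_p \text{ preserves } \bar\mu. \tag{6.1}$$

Let $M$ be the centraliser of $\bar\lambda_p$ in $\bar G_{\mathbb Q_p}$. It is a maximal torus, and it contains $\bar D_p$.

### 6.2. Leafwise measures

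Let $V=V^\pm$. We recall the properties of the leafwise measures $\nu_y$ of $\bar\mu$ along $V$ [EL10, §6]. They are Radon measures on $V$, defined up to a scalar for $y$ in a conull set $Y'$, and describe $\bar\mu$ along $u\mapsto yu$.

- **(L1)** The support of $\nu_y$ contains $1$. If $y$ and $yu$ are in $Y'$, then $\nu_y\propto u\,\nu_{yu}$.
- **(L2)** For $b\in A$ we have $\nu_{yb}\propto b^{-1}\nu_yb$ almost everywhere.
- **(L3)** A given conull set contains $yu$ for $\nu_y$-almost every $u$, for almost every $y$. If almost every $\nu_y$ is right invariant under a closed subgroup $W$, then $W$ preserves $\bar\mu$.

We take $Y'$ to be $B$-invariant, and such that (L2) holds at all its points, for all $b\in B$ and both signs. We normalise by $\nu_y(f)=1$, for a fixed $f\in C_c(V)$ with $f\geq0$ and $f(1)>0$.

**Lemma 8.** *For almost every $y$, the closed group $I_y=\{u\in V:u\nu_y\propto\nu_y\}$ is trivial.*

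*Proof.* By symmetry we take $V=V^+$. We have $I_{ya^{-j}}=a^jI_ya^{-j}$. By Poincaré recurrence, the two functions
$$\inf\{\|\log u\|:1\ne u\in I_y\},\qquad \sup\{\|\log u\|:u\in I_y\cap V_p\}$$
take only the values $0$ and $\infty$, almost everywhere.

Consider such a point $y$ with $I_y\ne\{1\}$. If $I_y\cap V_p$ is unbounded, it contains groups $\exp(\mathbb Z_p\xi_i)$ with $\|\xi_i\|\to\infty$, hence a non-trivial one-parameter subgroup. Otherwise $I_y\cap V_p$ is trivial, and there are $u_i\to1$ in $I_y$ with non-trivial real components. The limits of suitable powers of the $u_i$ then fill a non-trivial one-parameter subgroup of $V_\infty$.

Suppose the lemma false. For $v\in\Pi$, let $W_y$ be the group generated by the one-parameter subgroups of $I_y\cap V_v$. It is the exponential of a Lie subalgebra, and for some $v$ it is non-trivial on a set of positive measure. Its Lie algebra defines an $A$-equivariant measurable map to a union of Grassmannians. By Lemma 5 and ergodicity, $W_y$ is almost everywhere equal to one group $W\ne\{1\}$, normalised by $A$.

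For $w\in W$ write $w\nu_y=\chi_y(w)\nu_y$. Then $\chi_{ya^j}(w)=\chi_y(a^jwa^{-j})\to1$, so $\chi_y=1$ almost everywhere, by recurrence. By (L1) and (L3), $\nu_y$-almost every $u$ normalises $W$. Thus $\nu_y$ is a left $W$-invariant measure on the normaliser of the unimodular group $W$, and so it is right $W$-invariant. By (L3), this contradicts (6.1). ∎

### 6.3. The covering estimate

We call $b\in A$ *$\eta$-small* if $\mathrm{Ad}\,b_v$ is within $\eta$ of the identity for both $v\in\Pi$. Distances in $\bar G(\mathbb Q_p)$ are taken in a fixed matrix embedding.

**Proposition 9.** *Let $\theta>0$. There are a relatively compact Borel set $Z\subset Y'$ of positive measure, a compact set $\mathcal N\subset G(\mathbb A)$, and constants $\eta,c>0$ with the following property.*

*Let $y\in Y'$ and $n\ge1$. Let $F\subset B$ be finite, with $yF\subset Z$, and with $b^{-1}b'$ $\eta$-small for all $b,b'\in F$. Then $F$ can be partitioned into at most $ce^{\theta n}$ classes such that, for $b,b'$ in one class,*
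$$yb'=ybk\quad\text{with}\quad k\in\mathcal N^{-1}\mathcal N,\qquad \mathrm{dist}\bigl(\bar k_p,M(\mathbb Q_p)\bigr)\le cp^{-n}. \tag{6.2}$$

*Proof.* We write the argument for $V^+$ and $a$. The same choices are made simultaneously for $V^-$ and $a^{-1}$.

Fix a compact neighbourhood $\Omega$ of $1$ in $V^+$, and put $\Omega_j=a^j\Omega a^{-j}$. Choose $\omega$ such that $\Omega$ is covered by $\omega$ left translates of $\Omega_1$. Let $0<\varepsilon<1/3$, to be fixed below.

**First step: a good set.** By Lusin's theorem and Lemma 8, there is a compact set $\mathcal K\subset Y'$ of measure greater than $1-\varepsilon^2$ on which $y\mapsto\nu_y$ is vaguely continuous and $I_y$ is trivial. Let $Z$ be the set of $y\in\mathcal K$ such that, for all $n\geq1$ and both signs,
$$\#\{0\le j<n: ya^{\pm j}\notin\mathcal K\}\le\varepsilon n .$$
The maximal ergodic inequality gives $\bar\mu(Z)\ge1-3\varepsilon$.

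**Second step: a compactness argument.** There are $\eta>0$ and a neighbourhood $O$ of $1$ in $G(\mathbb A)$ with the following property. Suppose that
$$z,z'\in\mathcal K,\qquad z'=z\,h^{-1}u\,h',\qquad \nu_{z'}\propto b^{-1}\nu_zb,$$
where $h,h'\in O$, $u\in\Omega^{-1}\Omega$, and $b$ is $\eta$-small. Then $u\in\Omega_1$.

If not, we shrink $O$ and $\eta$ and pass to a limit. We find $z,z'\in\mathcal K$ and $u\ne1$ with $z'=zu$ and $\nu_{z'}=\nu_z$. Then $u\in I_z$ by (L1), a contradiction.

**Third step: charts.** Choose a compact neighbourhood $\mathcal N$ of $1$ so small that each of its elements is a product $uh$, with
$$u\in U^+,\quad \bar u\in\Omega,\qquad h\in P^-,\quad a^{-j}ha^j\in O\ \text{ for all } j\ge0 .$$
Cover $\mathcal K$ by finitely many sets $y_0\mathcal N$. We sort the $b\in F$ according to a chart containing $yb$, and write $yb=y_0k_b$ with $k_b=u_bh_b$. We sort them further according to
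$$J=\{0\le j<n:yba^j\notin\mathcal K\}.$$
There are at most $e^{\phi(\varepsilon)n}$ possible sets $J$, where $\phi(\varepsilon)=-\varepsilon\log\varepsilon-(1-\varepsilon)\log(1-\varepsilon)$.

**Fourth step: counting.** Let $b,b'$ have the same chart and the same $J$, and let $0\le j<n$ with $j\notin J$. The points $z=yba^j$ and $z'=yb'a^j$ lie in $\mathcal K$, and
$$z'=z\,(a^{-j}h_ba^j)^{-1}\,(a^{-j}u_b^{-1}u_{b'}a^j)\,(a^{-j}h_{b'}a^j).$$
Since $A$ is abelian we also have $z'=zb^{-1}b'$. So $\nu_{z'}$ is proportional to the conjugate of $\nu_z$ by an $\eta$-small element. By the second step, if $\bar u_b$ and $\bar u_{b'}$ lie in a common left translate of $\Omega_j$, then $\bar u_{b'}\in\bar u_b\Omega_{j+1}$.

Consider the number of left translates of $\Omega_j$ needed to cover these $\bar u_b$. It equals $1$ for $j=0$. From $j$ to $j+1$ it does not increase if $j\notin J$, and it is multiplied by at most $\omega$ if $j\in J$. So $\omega^{\varepsilon n}$ translates of $\Omega_n$ suffice, and we sort the $b$ according to them.

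Doing this for both signs, with the same charts, gives $O\bigl(e^{2\phi(\varepsilon)n}\omega^{2\varepsilon n}\bigr)$ classes. As $\omega$ does not depend on $\varepsilon$, this is $O(e^{\theta n})$ for small $\varepsilon$.

**Final step.** For $b,b'$ in one class put $k=k_b^{-1}k_{b'}=h_b^{-1}u_b^{-1}u_{b'}h_{b'}$. The $p$-component of $\bar u_b^{-1}\bar u_{b'}\in\Omega_n^{-1}\Omega_n$ is within $O(p^{-n})$ of $1$. So $\bar k_p$ is within $O(p^{-n})$ of $M(\mathbb Q_p)V_p^-$. By the other sign, it is within $O(p^{-n})$ of $V_p^+M(\mathbb Q_p)$.

The product $V_p^+\times M(\mathbb Q_p)\times V_p^-$ gives analytic coordinates near $1$, and we may take $\mathcal N$ small enough to use them. The first and third coordinates of $\bar k_p$ are then $O(p^{-n})$, which is (6.2). ∎

## 7. Proof of Theorem 3 – Rationality and conclusion

### 7.1. Rationality of the centraliser

Identify the Lie algebra of $\bar G$ with $\mathbb Q^d$. Let $\mathfrak m$ be the Lie algebra of $M$, and $r$ its dimension, which is the absolute rank of $\bar G$. For $g\in G(\mathbb A)$ put
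$$\mathfrak m_g=\mathrm{Ad}(\bar g_p)\mathfrak m\subset\mathbb Q_p^d .$$
The property that $\mathfrak m_g$ is defined over $\mathbb Q$ depends only on $\Lambda g$, and is $A$-invariant.

A rational matrix has *height at most $N$* if it is an integer matrix with entries in $[-N,N]$, divided by a positive integer at most $N$.

**Proposition 10.** *For almost every $g$, the space $\mathfrak m_g$ is defined over $\mathbb Q$.*

*Proof.* We may assume $d\geq 1$. Let $\sigma\ge d$ be the constant of Lemma A.1 below, and let $\kappa$ be a growth exponent for $\mathcal P$. Put
$$\tau=\frac1{3\sigma},\qquad N=p^{\tau n},\qquad Q=N^{1/(5C)},$$
and define $\theta>0$ by $e^{3\theta n}=Q^{\kappa/2}$. It does not depend on $n$.

Apply Proposition 9 with this $\theta$. Choose a Borel section $y\mapsto g(y)\in G(\mathbb A)$ over $Z$, with relatively compact image. We remove finitely many primes from $\mathcal P$, including $p$. We may then assume, for each $q\in\mathcal P$, that $q>2C+1$, and that $K$, $\mathcal N$ and the $g(y)$ act on $\mathbb Q_q^d$ through $\mathrm{GL}_d(\mathbb Z_q)$.

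Call $y\in Z$ *$n$-closing* if there is a rational matrix $\gamma$ such that
$$\mathrm{height}(\gamma)\le p^{\tau n},\qquad\dim\ker(\gamma-1)\le r,\qquad\|\gamma\xi-\xi\|_p\le p^{-n/2}\|\xi\|_p\ \ (\xi\in\mathfrak m_{g(y)}). \tag{7.1}$$
Let $Z_n$ be the set of points of $Z$ which are not $n$-closing. We claim that
$$\bar\mu(Z_n)\le e^{-\theta n}\quad\text{for all large } n. \tag{7.2}$$
Granting this, almost every $y\in Z$ is $n$-closing for all large $n$, by the Borel–Cantelli lemma. Lemma A.2 then shows that $\mathfrak m_{g(y)}$ is rational, and ergodicity concludes the proof.

**Choice of the translates.** For $q\le Q$ in $\mathcal P$, the matrices $\mathrm{Ad}\,b_{q,\infty}$ are simultaneously diagonal, with eigenvalues of absolute value between $Q^{-C}$ and $Q^C$. The $p$-components of the $b_q$ lie in a compact group. We can therefore divide these primes into $(\log Q)^{O(1)}$ sets, within each of which every $b_q^{-1}b_{q'}$ is $\eta$-small. For large $n$ one of these sets, say $\mathcal P_n$, has at least $e^{3\theta n}$ elements.

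Fix $y\in Y'$, and apply Proposition 9 to the $b_q$ with $q\in\mathcal P_n$ and $yb_q\in Z_n$. Let $q_0,\dots,q_m$ be the primes in one class. We shall show that $m=O(n)$, uniformly in $y$.

**Rational elements.** Put $g=g(yb_{q_0})$, and write $yb_{q_i}=yb_{q_0}k_i$ as in (6.2). For $1\le i\le m$ the element
$$g\,b_{q_0}^{-1}b_{q_i}\,k_i^{-1}g^{-1}$$
lies in $\Lambda$. It therefore acts on $\mathbb Q^d$ by a rational matrix $\gamma_i$. We examine $\gamma_i$ at each place.

- At infinity its norm is $O(Q^{2C})$. Its denominator divides a fixed integer times $(q_0q_i)^{\lfloor C\rfloor}$. So its height is $O(Q^{4C})$, which is at most $N$ for large $n$.
- At $p$, it is within $O(p^{-n})$ of a bounded element of $\mathrm{Ad}(\bar g_pM\bar g_p^{-1})$. This torus fixes $\mathfrak m_g$, and is diagonal in a basis of $\overline{\mathbb Q}_p^{\,d}$ which stays bounded, with bounded inverse. For large $n$, the third condition of (7.1) and the hypothesis of Lemma A.1 both hold.
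- At $q=q_i$, it lies in $\mathrm{GL}_d(\mathbb Z_q)\,\mathrm{Ad}\,\bar\lambda_q(q)\,\mathrm{GL}_d(\mathbb Z_q)$.

The group $\lambda_q(\mathbb Z_q^\times)$ preserves $\mathbb Z_q^d$, and the weights of $\bar\lambda_q$ are distinct modulo $q-1$. Averaging over the $(q-1)$-th roots of unity shows that the weight projectors are integral. Since $\bar\lambda_q$ is regular, its zero weight has multiplicity $r$. Hence exactly $r$ of the elementary divisors of $\gamma_i$ at $q_i$ are units.

**A regular element.** Let $\Delta\le N^\sigma=p^{n/3}$ be the integer given by Lemma A.1. Suppose that $q_i\nmid\Delta$ for some $i\geq1$. Then $\gamma_i$ is diagonalisable by an element of $\mathrm{GL}_d(\overline{\mathbb Z}_{q_i})$, so its eigenvalues have the same valuations as its elementary divisors. Only $r$ of them are units, whence $\dim\ker(\gamma_i-1)\le r$. Thus $\gamma_i$ satisfies (7.1) at the point $yb_{q_0}$, contrary to $yb_{q_0}\in Z_n$.

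So $q_1\cdots q_m$ divides $\Delta$, and $m=O(n)$. Summing over the classes, we get
$$\#\{q\in\mathcal P_n:yb_q\in Z_n\}=O(ne^{\theta n}).$$
We integrate over $y$. Since every $b_q$ preserves $\bar\mu$, we obtain $e^{3\theta n}\bar\mu(Z_n)=O(ne^{\theta n})$. This proves (7.2). ∎

### 7.2. Conclusion

In characteristic zero, a connected algebraic subgroup is determined by its Lie algebra. By Proposition 10, the torus $\bar g_pM\bar g_p^{-1}$ is therefore defined over $\mathbb Q$ for almost every $g$. Its inverse images in $G$ form an equivariant family. By (Min), $M$ is normal in $\bar G$, and a normal torus of a connected group is central. But $M$ is its own centraliser. Hence **$G/L$ is a torus.**

By Lemma 7(1), the radical of $L$ is unipotent, and each $\mathbb Q$-simple factor of $L/R_u(L)$ is isotropic at $\infty$ or at $p$. It follows that $L=[G,G]R_u(G)$. Strong approximation and the Kneser–Tits theorem [PR, §§7.2, 7.4] now give
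$$\Lambda=\overline{G(\mathbb Q)\,G(\mathbb A)^+}.$$

So $\Lambda$ is normal in $G(\mathbb A)$, with abelian quotient $Y$. It acts trivially on $Y$, hence preserves $\mu$ by (5.1). Thus $\mu$ is invariant under the normal subgroup $\Sigma=\overline{\Lambda A}$.

The map $X\to\Sigma\backslash G(\mathbb A)$ is $A$-invariant, so it is almost everywhere constant. Therefore $\mu$ is carried by one set $[\Sigma g]$. As $Y$ is abelian, replacing $A$ by $gAg^{-1}$ does not change $\Sigma$. This proves Theorem 3, with $H=G$. ∎

## Appendix. Two Diophantine lemmas

**Lemma A.1.** *There is $\sigma\ge d$, depending only on $d$, with the following property. Let $N\ge2$, and let $\gamma_1,\dots,\gamma_m\in M_d(\mathbb Q)$ have height at most $N$. Suppose that there is $t\in\mathrm{GL}_d(\overline{\mathbb Q}_p)$, with $\|t^{\pm1}\|_p\le N$, such that every $t^{-1}\gamma_it$ is within $N^{-\sigma}$ of a diagonal matrix.*

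*Then there is a positive integer $\Delta\le N^\sigma$ such that, for every prime $q\nmid\Delta$, the $\gamma_i$ are diagonalisable by an element of $\mathrm{GL}_d(\overline{\mathbb Z}_q)$.*

*Proof.* The exponents $O(1)$ below depend only on $d$, and $\sigma$ is taken large compared with them. We use that a non-zero rational matrix of height $N^{O(1)}$ has $p$-adic norm at least $N^{-O(1)}$.

Each $\gamma_i\gamma_j-\gamma_j\gamma_i$ has height $N^{O(1)}$ and $p$-adic norm at most $N^{O(1)-\sigma}$, so it vanishes. The unital algebra $\mathcal E$ generated by the $\gamma_i$ is thus commutative. It has a basis of monomials of degree less than $d^2$. Clearing denominators, we get a basis $z_1,\dots,z_e$ of integer matrices with entries at most $N^{O(1)}$. Each $t^{-1}z_jt$ is within $N^{O(1)-\sigma}$ of a diagonal matrix. Put
$$\Delta=\bigl|\det\bigl(\mathrm{tr}\,z_iz_j\bigr)\bigr|\le N^{O(1)} .$$

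Suppose $\Delta=0$. By Cramer's rule, some integer combination $z\ne0$ of the $z_j$, with coefficients at most $N^{O(1)}$, is orthogonal to $\mathcal E$ for the trace form. All positive powers of $z$ have trace zero, so $z^d=0$. As $t^{-1}zt$ is within $N^{O(1)-\sigma}$ of a diagonal matrix, this forces $\|z\|_p\le N^{O(1)-\sigma/d}$. Hence $z=0$, a contradiction.

Now let $q\nmid\Delta$, and $\mathcal O=\mathcal E\cap M_d(\mathbb Z)$. The matrix trace form on $\mathcal O$ is non-degenerate modulo $q$, so $\mathcal O/q\mathcal O$ is reduced. By Hensel's lemma $\mathcal O\otimes\overline{\mathbb Z}_q\simeq\overline{\mathbb Z}_q^{\,e}$. Its idempotents are integral matrices, and they split $\overline{\mathbb Z}_q^{\,d}$ into eigenspaces of $\mathcal E$. ∎

**Lemma A.2.** *Let $0<\tau<1/(2d)$, and let $\mathfrak n\subset\mathbb Q_p^d$ be a subspace of dimension $r$. Suppose that for every large $n$ some rational matrix $\gamma_n$ satisfies* (7.1)*, with $\mathfrak n$ in place of $\mathfrak m_{g(y)}$. Then $\mathfrak n$ is defined over $\mathbb Q$.*

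*Proof.* We may assume $0<r<d$. Clearing the denominator of $\gamma_n-1$ gives an integer matrix $z_n$, with entries $O(p^{\tau n})$, whose restriction to $\mathfrak n$ has norm at most $p^{-n/2}$.

Stack $z_n$ and $z_{n+1}$ into a $2d\times d$ matrix. Take a basis of $\mathbb Z_p^d$ which begins with a basis of $\mathfrak n\cap\mathbb Z_p^d$. In this basis the first $r$ columns have norm at most $p^{-n/2}$. Hence all minors of size $d-r+1$, in any basis of $\mathbb Z_p^d$, have $p$-adic absolute value at most $p^{-n/2}$. In the standard basis these minors are integers of size $O(p^{d\tau n})$, so they vanish for large $n$.

Thus $\ker z_n\cap\ker z_{n+1}$ has dimension at least $r$, while each kernel has dimension at most $r$. So $\ker z_n$ is one rational subspace $\mathfrak t$, of dimension $r$, for all large $n$.

The matrix $z_n$ has a non-zero minor of size $d-r$, which is an integer of size $O(p^{d\tau n})$. Its non-zero elementary divisors over $\mathbb Z_p$ therefore have absolute value $\gg p^{-d\tau n}$. For $\xi\in\mathfrak n$ it follows that
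$$\mathrm{dist}(\xi,\mathfrak t\otimes\mathbb Q_p)\ll p^{d\tau n-n/2}\|\xi\|_p\longrightarrow0 .$$
Hence $\mathfrak n=\mathfrak t\otimes\mathbb Q_p$. ∎

## References

[B] A. Borel, *Linear algebraic groups*, 2nd ed., Springer, 1991.

[BL] J. Bourgain, E. Lindenstrauss, Entropy of quantum limits, *Comm. Math. Phys.* 233 (2003).

[CSD] J. W. S. Cassels, H. P. F. Swinnerton-Dyer, On the product of three homogeneous linear forms and indefinite ternary quadratic forms, *Philos. Trans. Roy. Soc. London A* 248 (1955).

[D] P. Deligne, Variétés de Shimura: interprétation modulaire, et techniques de construction de modèles canoniques, *Proc. Sympos. Pure Math.* 33, part 2 (1979).

[EF] M. Einsiedler, A. Fish, Rigidity of measures invariant under the action of a multiplicative semigroup of polynomial growth on $\mathbb T$, arXiv:0804.3586.

[EK] M. Einsiedler, A. Katok, Rigidity of measures – the high entropy case and non-commuting foliations, *Israel J. Math.* 148 (2005).

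[EKL] M. Einsiedler, A. Katok, E. Lindenstrauss, Invariant measures and the set of exceptions to Littlewood's conjecture, *Ann. of Math.* 164 (2006).

[EL10] M. Einsiedler, E. Lindenstrauss, Diagonal actions on locally homogeneous spaces, *Clay Math. Proc.* 10 (2010).

[EL15] M. Einsiedler, E. Lindenstrauss, On measures invariant under tori on quotients of semisimple groups, *Ann. of Math.* 181 (2015).

[EL23] M. Einsiedler, E. Lindenstrauss, Rigidity of non-maximal torus actions, unipotent quantitative recurrence, and Diophantine approximations, arXiv:2307.04163.

[F] H. Furstenberg, Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation, *Math. Systems Theory* 1 (1967).

[KS] A. Katok, R. Spatzier, Invariant measures for higher-rank hyperbolic abelian actions, *Ergodic Theory Dynam. Systems* 16 (1996).

[L] E. Lindenstrauss, Adelic dynamics and arithmetic quantum unique ergodicity, in *Current Developments in Mathematics 2004*, International Press, 2006.

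[LW] E. Lindenstrauss, B. Weiss, On sets invariant under the action of the diagonal group, *Ergodic Theory Dynam. Systems* 21 (2001).

[M] G. Margulis, Problems and conjectures in rigidity theory, in *Mathematics: Frontiers and Perspectives*, AMS, 2000.

[MT] G. Margulis, G. Tomanov, Invariant measures for actions of unipotent groups over local fields on homogeneous spaces, *Invent. Math.* 116 (1994).

[PR] V. Platonov, A. Rapinchuk, *Algebraic groups and number theory*, Academic Press, 1994.

[R] M. Ratner, Raghunathan's conjectures for Cartesian products of real and $p$-adic Lie groups, *Duke Math. J.* 77 (1995).

[RYZ] R. Richard, A. Yafaev, T. Zamojski, *Homogeneous dynamics and unlikely intersections*, arXiv preprint, 2018.

[T] G. Tomanov, Orbits on homogeneous spaces of arithmetic origin and approximations, *Adv. Stud. Pure Math.* 26 (2000), 265–297.
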